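\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\we}{\wedge}

\begin{document}

\title[Closed $G_2$-structures with $b_3=0$]{Closed $G_2$-structures on compact manifolds with vanishing third Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this note we construct infinitely many compact 7-manifolds which admit a closed $G_2$-structure and have the rational cohomology ring of $T^2\times S^5$. Thus a closed $G_2$-structure on a compact manifold does not force the third Betti number to be positive, which answers a long-standing question. Our examples are free quotients of a product by $\Z_2\times\Z_2$. One factor is a 3-manifold with an Anosov flow, and the other is the unit tangent bundle of a foliation on a 3-orbifold.
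\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Closed $G_2$-structures are the starting point of the known constructions of compact manifolds with holonomy $G_2$ \cite{Joyce}. They also occur on compact manifolds without torsion-free $G_2$-structures \cite{Fernandez}. Little is known about the restrictions which they impose on the topology. A compact 7-manifold with a torsion-free $G_2$-structure has $b_3>0$ \cite{Bonan}, whereas coclosed $G_2$-structures exist on all compact spin 7-manifolds \cite{CN}. It is a long-standing question whether a compact 7-manifold with $b_3=0$ can carry a closed $G_2$-structure, see \cite[\S 1]{FFR}.

In this note we show that it can. \emph{There are infinitely many compact 7-manifolds with Betti numbers $(1,2,1,0,0,1,2,1)$ which admit a closed $G_2$-structure}, see Theorem \ref{main}. The closest earlier work is due to Fern\'andez, Fino and Raffero \cite{FFR}. They found unimodular Lie algebras with $b_3=0$ admitting closed $G_2$-structures, one of them with exactly these Betti numbers, but the corresponding Lie groups have no lattices. If $b_3=0$, then a closed $G_2$-structure is exact, and the subsequent literature gives obstructions to exactness \cite{FS}, \cite{FMR}, \cite{Kennon}. In particular, no left-invariant $G_2$-structure on a Lie group induces an exact one on a compact quotient \cite{FMR}. There are no compact homogeneous examples either \cite{PR}.

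Recall that a $G_2$-structure on a 7-manifold is given by a differential 3-form $\phi$ which is \emph{definite} at each point, see Definition \ref{def}. The structure is called \emph{closed} (resp. \emph{exact}), if $\phi$ is closed (resp. exact). Our compact manifolds are connected and have no boundary. Homology and cohomology have real coefficients, unless we say otherwise.

The note is arranged in the following way. In section 2 we give a criterion for an exact 3-form on a product $X^4\times F^3$ to be definite. In section 3 we construct the factor $F$, see Proposition \ref{propF}. In section 4 we construct a factor $X$ with two periodic ends, see Lemma \ref{lemT} and Proposition \ref{propc}. In section 5 we glue the two ends together, divide by a finite group and compute the cohomology.

Let us explain our method. The factor $F$ carries a volume-preserving Anosov flow with exact flux form. The factor $X$ carries the geodesic flow of a foliation $dt=0$ by negatively curved surfaces. These two flows yield an exact 3-form containing six of the seven monomials of the standard $G_2$-form. The seventh monomial comes from the growth of leafwise distances in $t$. This is a version of the flaring condition of Bestvina and Feighn \cite{BF}, which is known to follow from the hyperbolicity of the total space \cite{MS}. All other monomials become negligible after a rescaling, of the kind used in Donaldson's adiabatic limits \cite{Donaldson}. The hardest part is to remove the third cohomology, and this needs two further ingredients. First, the flow on $F$ commutes with an orientation-reversing involution, which kills the volume class of $F$. Second, the form $dt$ is multiplied by $1+\sqrt2$ when the ends are glued. The glued orbifold then has a torus bundle of Sol type as its underlying space, and the Euler class of the foliation vanishes. We spread the resulting error over a long neck. Hyperbolic dynamics on circle bundles over hyperbolic 3-manifolds has recently been found by Fenley, Mann and Potrie \cite{FMP}. Our 4-manifolds are relatives of theirs, though our proofs do not use their results.

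Finally we note that our examples have $b_1=2$. The problem whether $S^7$ admits a closed $G_2$-structure, see e.g. \cite{FF}, is not settled here.

\section{The group $G_2$ and definite 3-forms on a product}

In this section we recall the notion of a definite 3-form. Then we reduce the construction of exact definite 3-forms to the construction of suitable coframes in dimensions 4 and 3.

\subsection{The group $G_2$ and definite 3-forms}

Let $e^1,\dots,e^7$ be a basis of $(\R^7)^*$. We abbreviate $e^i\we e^j\we e^k$ to $e^{ijk}$.

\begin{definition}\label{def}
(see \cite{Bryant}) A 3-form on $\R^7$ is \emph{definite}, if it lies in the $GL(\R^7)$-orbit of
$$e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.$$
The stabilizer of this form is the group $G_2$.
\end{definition}

The definite forms make up an open subset of $\Lambda^3(\R^7)^*$ \cite{Bryant}.

\begin{lemma}\label{fano}
For all positive numbers $q_1,\dots,q_7$ the following form is definite:
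$$q_1e^{123}+q_2e^{145}+q_3e^{167}+q_4e^{246}-q_5e^{257}-q_6e^{347}-q_7e^{356}.$$
\end{lemma}

\begin{proof}
Let $I$ be the incidence matrix of the seven triples of indices. Any two triples have exactly one common index. Hence $II^t$ is the sum of $2\,\mathrm{Id}$ and the matrix with all entries 1, so $I$ is invertible. Therefore we can make all $q_i$ equal to 1 by multiplying the $e^j$ by positive numbers.
\end{proof}

\subsection{Reduction to a problem on two factors}

Let $X$ be a 4-manifold with a smooth coframe $(dt,\alpha,h,\theta)$, where $dt$ denotes a closed 1-form. Let $(T,\xi,H,V)$ be the dual frame. We assume that for some functions $\kappa$ and $\nu$
\begin{equation}\label{strX}
\begin{aligned}
d\alpha&\equiv\theta\we h &&\mod dt,\\
dh&\equiv\alpha\we\theta &&\mod (dt\we h,\ dt\we\theta),\\
d\theta&\equiv\kappa\,\alpha\we h+\nu\,dt\we\alpha &&\mod (dt\we h,\ dt\we\theta).
\end{aligned}
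\end{equation}
Let $F$ be a 3-manifold with a coframe $(\gamma,f^1,f^2)$ of class $C^1$ and a smooth 1-form $\eta$. We assume that for some functions $r_0,r_1,r_2$
\begin{equation}\label{strF}
\begin{gathered}
df^1\equiv r_1\gamma\we f^1,\qquad df^2\equiv-r_2\gamma\we f^2 \mod f^1\we f^2,\\
d\eta=r_0f^1\we f^2.
\end{gathered}
\end{equation}
Given positive constants $\delta,\Lambda,\rho$ and a smooth 1-form $c$ on $X$, we define a 2-form on $X\times F$ by
\begin{equation}\label{beta}
\beta(\rho,c)=h\we f^1+\theta\we f^2+\rho\Lambda\,dt\we(\alpha-\eta)+\frac{\delta^2}{\Lambda}\,c\we\gamma .
\end{equation}
The coefficients of a form are taken with respect to the coframes above.

\begin{lemma}\label{crit}
For all $C,C'\ge1$ there are $\delta=\delta(C)>0$ and $\Lambda=\Lambda(C,C')$ with the following property. Suppose that at a point of $X\times F$
\begin{enumerate}
\item[(i)] the numbers $\kappa,r_0,r_1,r_2,\rho$ and $dc(T,\xi)$ lie in $[1/C,C]$, and the coefficients of $c,dc,d\gamma$ are bounded by $C$;
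\item[(ii)] $|\nu|\le\delta^2$;
\item[(iii)] the coefficients of $dh,d\theta,df^1,df^2$ are bounded by $C'$.
\end{enumerate}
Then at this point $d\beta(\rho,c)$, written in our coframe, lies in a compact set of definite forms which depends only on $C$ and $C'$.
\end{lemma}

\begin{proof}
Let $\delta\le1\le\Lambda$, and set $\eps=\delta/\Lambda$ and $q=dc(T,\xi)$. By (\ref{strX}) and (\ref{strF})
\begin{align*}
d\beta={}&\alpha\we\theta\we f^1+\kappa\,\alpha\we h\we f^2+r_1\gamma\we h\we f^1-r_2\gamma\we\theta\we f^2\\
&+\rho\Lambda\,dt\we(h\we\theta+r_0f^1\we f^2)+\delta\eps q\,dt\we\alpha\we\gamma+\mathcal R,
\end{align*}
where the remainder $\mathcal R$ is described below. In the coframe
$$e^1=\Lambda\,dt,\quad e^2=\gamma,\quad e^3=-\alpha,\quad (e^4,e^5,e^6,e^7)=\eps^{-1}(h,\theta,f^1,f^2)$$
the form $\eps^{-2}(d\beta-\mathcal R)$ equals
$$qe^{123}+\rho e^{145}+\rho r_0e^{167}+r_1e^{246}-r_2e^{257}-\kappa e^{347}-e^{356}.$$
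By Lemma \ref{fano} it lies in a compact set of definite forms depending only on $C$. Let $\bullet$ stand for any of $h,\theta,f^1,f^2$. The following table lists the terms of $\mathcal R$ and their contributions to the coefficients of $\eps^{-2}\mathcal R$ in the coframe $(e^i)$.
$$
\begin{array}{ll}
\text{Term} & \text{Contribution}\\[2pt]
\nu\,dt\we\alpha\we f^2 & |\nu|/\delta\le\delta\\
dt\we\bullet\we\bullet,\text{ coming from } dh,\ d\theta & O(C'/\Lambda)\\
\bullet\we f^1\we f^2,\text{ coming from } df^1,\ df^2 & O(C'\eps)\\
\text{the other monomials of }\delta\eps\,d(c\we\gamma)\qquad & O(C^2\delta)
\end{array}
$$
In the last line we use that every monomial except $dt\we\alpha\we\gamma$ has a factor $\bullet$. It remains to choose $\delta$ small in terms of $C$, and then $\Lambda$ large in terms of $C$ and $C'$.
\end{proof}

Both factors will be built from the same linear map. Let $T^2=\R^2/\Z^2$ have coordinates $(a,b)$, and set
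$$B(a,b)=(2a+b,a),\qquad \lambda=1+\sqrt2,\qquad t=\lambda a+b,\qquad y=a-\lambda b.$$
Then $\det B=-1$, $B^*dt=\lambda\,dt$ and $B^*dy=-\lambda^{-1}dy$. On $W=\R\times T^2$, with first coordinate $x$, we consider the commuting maps
$$\iota(x,p)=(x,-p),\qquad \Psi_n(x,p)=(x-n,Bp)\quad (n\ge1\text{ odd}).$$

\section{A 3-manifold admitting an Anosov flow with exact flux form}

In this section we construct a compact 3-manifold $F$ satisfying (\ref{strF}). We start with a suspension flow. In subsection 3.1 we apply Goodman's surgery \cite{Goodman}, in order to obtain closed orbits whose homology classes have opposite signs. In subsection 3.2 we slow down the flow near one of them, as Katok did for diffeomorphisms \cite{Katok}, in order to make the flux form exact.

\subsection{Surgery on a torus bundle}

Let $Y=W/\langle\Psi_1^2\rangle$. The maps $\iota$ and $j=\Psi_1$ induce commuting involutions of $Y$. Set $s=x\log\lambda$, so that $s$ has period $s_1=2\log\lambda$, and let
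$$Z=\p_s,\quad \omega^1=e^sdt,\quad \omega^2=e^{-s}dy,\quad A=\omega^1\we\omega^2,\quad Q=(\omega^1)^2-(\omega^2)^2 .$$
The 2-form $A$ is closed, and $Z$ spans its kernel. Both involutions preserve $Z$, and
\begin{equation}\label{signs}
j^*(\omega^1,\omega^2)=(\omega^1,-\omega^2),\qquad \iota^*(\omega^1,\omega^2)=(-\omega^1,-\omega^2).
\end{equation}
The quadratic form $L_ZQ=2(\omega^1)^2+2(\omega^2)^2$ is positive definite on $TY/\R Z$.

Since $B^2\equiv\mathrm{Id}\bmod 2$, the points $(0,0)$, $(\frac12,0)$, $(0,\frac12)$, $(\frac12,\frac12)$ lie on four closed orbits $O_0,O_1,O_2,O_3$. The map $\iota$ preserves each of them. The map $j$ preserves $O_0$ and $O_3$, and it exchanges $O_1$ and $O_2$. On a thin tube around the orbit of such a point $p$ we use the coordinates $s$, $u=e^s(t-t(p))$ and $v=e^{-s}(y-y(p))$. In these coordinates
$$Z=\p_s+u\p_u-v\p_v,\qquad \omega^1=du-u\,ds,\qquad \omega^2=dv+v\,ds .$$

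For a small $u_0>0$ consider the annulus $\{u=v\in[u_0,2u_0]\}$ in the tube around $O_1$. It is transverse to $Z$, and on it $A=2u\,du\we ds$ and $Q=-4u\,du\,ds$. Let $\psi$ be a smooth non-decreasing function, equal to 0 near $u_0$ and to $2s_1$ near $2u_0$. We cut along the annulus and reglue it, so that an orbit arriving at $(u,s)$ continues from $(u,s-\psi(u))$. The gluing map is the identity near the boundary of the annulus. It preserves $A$, and it pulls $Q$ back to
\begin{equation}\label{jump}
Q+4u\psi'(u)\,du^2\ge Q.
\end{equation}
We transport this operation by $\iota$, $j$ and $j\iota$ to three other annuli. The four annuli are disjoint. Let $F$ be the resulting manifold, with the smooth structure given by flow boxes across the annuli. Then $Z,A,\iota,j$ are smooth on $F$. The manifold $F$ is oriented by $Z$ and $A$. The involution $\iota$ preserves the orientation, while $j$ reverses it and has no fixed point.

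\begin{lemma}\label{homF}
The space $H_1(F)$ has dimension 1, and $\iota$ and $j$ act trivially on it. The classes $[O_0]$ and $[O_3]$ are nonzero and have opposite signs.
\end{lemma}

\begin{proof}
Let $Y^\circ=Y\setminus(O_1\cup O_2)$. It fibres over the circle with fibre a twice punctured torus $T^\circ$. Let $\mu$ be a meridian of $O_1$. Since $B^2$ has no eigenvalue 1 on $H^1(T^2)$, evaluation on $\mu$ maps the $B^2$-invariant part of $H^1(T^\circ)$ isomorphically onto $\R$. By the Wang sequence, $H_1(Y^\circ)$ has a basis $(\mu,\ell)$, where $\ell$ is the longitude $(u,v)=\mathrm{const}$ of $O_1$. The meridians of the two punctures of $T^\circ$ have opposite classes, and $B$ exchanges the punctures and reverses the orientation. So both involutions fix $\mu$. They also fix $[dx]$. Having finite order, they act trivially on $H_1(Y^\circ)$.

Write $[O_0]=\ell+k\mu$. The translation of $T^2$ by $(\frac12,\frac12)$ acts on $Y^\circ$. It maps $O_0$ to $O_3$, $\mu$ to $-\mu$, and $\ell$ to $j_*\ell=\ell$. Hence $[O_3]=\ell-k\mu$. Let $E$ be the segment from $(0,0)$ to $(\frac12,\frac12)$. The rectangle $[0,2]\times E$ shows that $[O_3]-[O_0]=\pm[B^2E-E]$. Thus $|2k|=|\zeta(B^2E-E)|$, where $\zeta\in H^1(T^\circ)$ is the restriction of a class on $Y^\circ$ with value 1 on $\mu$.

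The class $\zeta$ is the only $\iota$-invariant class with $\zeta(\mu)=1$, so we can describe it as follows. The punctures divide the circle $a+b=\frac12$ into the arcs $0<a<\frac12$ and $\frac12<a<1$. Coorient the first arc by $d(a+b)$ and the second one by $-d(a+b)$. Then $\pm2\zeta$ is the intersection number with the union of these arcs. The segment $E$ meets the circle only at $a=0.25$, which gives 1. The segment $B^2E$ ends at $(\frac72,\frac32)$. It meets the circle at $a=0.35,\ 1.05,\ 1.75,\ 2.45,\ 3.15$, which gives $4-1=3$. Hence $|2k|=1$.

The regluing commutes with the rotations in $s$. So the tube around $O_1$ remains a circle bundle over a disc, that is, a solid torus. Each of its two annuli contributes two full twists. These twists have the same sign, since $\iota$ rotates the disc and preserves $s$. Hence the new meridian is $\mu\pm4\ell$. The new meridian at $O_2$ is its image under $j$, so it has the same class. Therefore $H_1(F)=\R\ell$ and $\{[O_0],[O_3]\}=\{3\ell,-\ell\}$.
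\end{proof}

\subsection{The coframe on $F$}

\begin{proposition}\label{propF}
On $F$ there are smooth 1-forms $\gamma,\eta$ and 1-forms $f^1,f^2$ of class $C^1$ such that $(\gamma,f^1,f^2)$ is a coframe, (\ref{strF}) holds with positive continuous functions $r_0,r_1,r_2$, and
\begin{equation}\label{symF}
\begin{aligned}
\iota^*(\gamma,\eta,f^1,f^2)&=(\gamma,\eta,-f^1,-f^2),\\
j^*(\gamma,\eta,f^1,f^2)&=(\gamma,-\eta,f^1,-f^2).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
First we make $A$ exact. Let $\varrho\ge0$ be a smooth non-increasing function on $[0,\infty)$ with small support. On the tube around $O_i$, $i=0$ or $3$, the form $\varrho(u^2+v^2)\,du\we dv$ is closed. Its Poincar\'e dual is $(\pi\int\varrho)[O_i]$. By Lemma \ref{homF} we can choose $i$ and $\varrho$ so that $A+\varrho\,du\we dv$ is exact on $F$. We replace $A$ by this form. Setting $w=1/(1+\varrho)$, we replace $Z,\omega^1,\omega^2$ in the tube by
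$$Z=\p_s+w(u\p_u-v\p_v),\qquad \omega^1=du-wu\,ds,\qquad \omega^2=dv+wv\,ds,$$
and we change $Q$ accordingly. Then $A=w^{-1}\omega^1\we\omega^2$. The field $Z$ still spans the kernel of $A$ and is invariant under $\iota$ and $j$, and (\ref{signs}) remains valid. On the planes $ds=0$, which are preserved by the flow in the tube, we have
$$L_ZQ=2w(du^2+dv^2)+4w'(u\,du+v\,dv)^2>0,$$
because $w'\ge0$.

Next we show that the flow $\Phi_s$ of $Z$ is Anosov, arguing as in \cite{FH}. The form $Q$ on $TF/\R Z$ is bounded and uniformly nondegenerate of signature $(1,1)$. Away from the four annuli its derivative along the flow is uniformly positive, and by (\ref{jump}) its jumps at the annuli are nonnegative. Hence $\Phi_1^*Q-Q$ is uniformly positive definite. Thus $d\Phi_1$ maps the cones $Q\ge0$ uniformly into their interiors, and its iterates expand the vectors in these cones exponentially. The same holds for $d\Phi_{-1}$ and the cones $Q\le0$. By the cone criterion, see e.g. \cite[Chapter 5]{FiH}, the flow is Anosov. In $TF/\R Z$ its unstable line lies in $\{Q>0\}$ and its stable line lies in $\{Q<0\}$.

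The differential of a gluing map is joined to the identity by shears which do not decrease $Q$. So it preserves the sign of $\omega^1$ on $\{Q>0\}$, and its inverse preserves the sign of $\omega^2$ on $\{Q<0\}$. Hence $\omega^1$ orients the unstable line bundle, and $\omega^2$ orients the stable one.

Let $\gamma$ be a smooth 1-form with $\gamma(Z)=1$ which is invariant under $\iota$ and $j$. The flow preserves the volume form $\gamma\we A$. The weak stable and weak unstable plane fields of a smooth volume-preserving Anosov flow on a compact 3-manifold are of class $C^1$ \cite{HK}. Choose $C^1$ forms $f^1_0$ and $f^2_0$ whose kernels are these two plane fields, and which are positive on the unstable and the stable line respectively. After averaging with signs they transform as in (\ref{signs}). Set $f^i=\int_0^{s_2}\Phi_s^*f^i_0\,ds$. Then
$$Z\rfloor df^i=\Phi_{s_2}^*f_0^i-f_0^i .$$
For large $s_2$ this is a positive multiple of $f^1$ if $i=1$, and a negative multiple of $f^2$ if $i=2$. By the position of the two lines in the cones, $A$ is a positive multiple of $f^1\we f^2$. Finally, $\iota^*A=A$ and $j^*A=-A$, so we obtain $\eta$ by averaging a primitive of $A$ with signs.
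\end{proof}

\section{A foliated 3-orbifold and its unit tangent bundle}

In this section we construct the factor $X$. In subsections 4.1 and 4.2 we turn $W$ into a negatively curved orbifold $N$, in such a way that the leaves of the foliation $dt=0$ also carry metrics of negative curvature. In subsection 4.3 we find coframes satisfying (\ref{strX}) with arbitrarily small $\nu$ on the unit tangent bundle $X$ of this foliation. In subsection 4.4 we construct the 1-form $c$.

\subsection{A link transverse to the foliation}

Let $\Sigma(x,a,b)=(x+1,b,a)$ and $B_0(x,a,b)=(x,a+2b,b)$, so that $\Psi_n=B_0\circ\Sigma^{-n}$. Consider in $W$ the circle and the line
$$\Gamma_0=\{x=0,\ b=\tfrac14\},\qquad \Gamma_1=\{(x,\ \sqrt2-1+4x,\ \tfrac92x)\mid x\in\R\}.$$
Let $L^+$ be the union of their images under the group generated by $\Sigma$ and $\iota$. Since $\Sigma^2\Gamma_1=\Gamma_1$, it consists of four lines, and of two circles in each torus $x\in\Z$. It projects to eight closed geodesics in the flat torus $T^3=W/\langle\Sigma^2\rangle$.

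\begin{lemma}\label{rods}
These eight geodesics are disjoint, and their complement in $T^3$ has a complete hyperbolic metric of finite volume.
\end{lemma}

\begin{proof}
If $(x,a,b)\in\Gamma_1$, then the other three lines meet the torus at level $x$ in the points $(-a,-b)$ and $\pm(b+\frac12,a)$. The first one differs from $(a,b)$, because $9a-8b$ is irrational. For the other two, compare the values of $a+b$ and of $a-b$ respectively. At $x=0$ the lines have $b=0$ or $b=\pm(\sqrt2-1)$, so they miss $\Gamma_0$ and $\iota\Gamma_0$. By symmetry this proves the first assertion.

For the second assertion we use a theorem of Hui \cite[Theorem 3.1]{Hui}. It states that the complement of finitely many disjoint closed geodesics in $T^3$ is hyperbolic, if three of them have linearly independent directions and no two parallel ones are linearly isotopic in the complement of the others. A linear isotopy is a family of translations along a straight segment.

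The first condition is clear. The only parallel pairs are $(\Gamma_0,\iota\Gamma_0)$ and its image under $\Sigma$. A linear isotopy from $\Gamma_0$ to $\iota\Gamma_0$ which leaves the torus $x=0$ crosses the torus $x=1$, where it meets $\Sigma\Gamma_0$. One which stays in the torus $x=0$ passes through the circle $b=0$ or the circle $b=\sqrt2-1$, and so it meets a line. Hence Hui's theorem applies. The volume is finite, since the boundary of the link exterior consists of eight tori.
\end{proof}

Now we join $L^+$ to the link $L^-=B_0(L^+)=\Psi_n(L^+)$. Fix $\eps_0>0$ so small that the solid tori $x^2+(b\mp\frac14)^2\le4\eps_0^2$ are disjoint and meet $L^+$ only in their cores. Let $w_0:\R\to\R$ be a smooth, odd, non-decreasing function with $w_0(b+1)=w_0(b)+2$, which equals 0 on $[0,\frac14-\eps_0]$ and 1 on $[\frac14+\eps_0,\frac12]$. Note that $|w_0(b)-2b|\le1$. Let $\vartheta:\R\to[0,1]$ be a smooth function with $|\vartheta'|\le3$, which equals 0 near $[0,\infty)$ and 1 on $(-\infty,-\frac12]$. We define $\Theta:W\to W$ to be the identity for $x>0$, and for $x\le0$ we set
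$$\Theta(x,a,b)=\big(x,\ a+(1-\vartheta(x))w_0(b)+2\vartheta(x)b,\ b\big).$$
This bijection commutes with $\iota$ and equals $B_0$ for $x\le-\frac12$. It is discontinuous along two annuli inside our solid tori. However, it preserves these solid tori and their cores, and it restricts to a diffeomorphism of their complement. Let $L=\Theta(L^+)$.

\begin{lemma}\label{link}
The set $L$ is a smooth $\iota$-invariant link, and $dt$ vanishes nowhere along it. It coincides with $L^+$ for $x\ge0$ and with $L^-$ for $x\le-\frac12$.
\end{lemma}

\begin{proof}
Only the assertion on $dt$ needs a proof. The circles of $L$ are linear circles in the tori $x\in\Z$, and $\lambda$ is irrational. Along $\Gamma_1$ and $\Sigma\Gamma_1$ we have $da/dx\ge4$ and $db/dx\ge4$. Along their images under $\Theta$ we get $da/dx\ge4-3>0$ and $db/dx\ge4$, hence $dt/dx>0$. The other two lines are obtained by applying $\iota$.
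\end{proof}

\subsection{The orbifold $N$ and its metrics}

Let $\hat x$ be a function of $x$ with positive derivative, such that $\hat x'=1$ for $x\ge0$ and $\hat x'=\lambda^{-1}$ for $x\le-1$. We use $z=\hat x+iy$ and $t$ as coordinates on the universal cover of $W$. By Lemma \ref{link} the preimage of $L$ is a locally finite union of graphs $z=z_i(t)$, $t\in\R$. Given a prime $m$, let $N$ be the orbifold with underlying space $W$ and local group $\Z_m$ along $L$. Its charts $(\zeta,t)$ along $L$ are defined by $z=z_i(t)+\zeta^m$. The form $dt$ defines a foliation of $N$.

We use the following terminology on $N$, and later on its unit tangent bundle.

- A tensor field is \emph{tame}, if it is invariant under $x\mapsto x+2$ outside a compact set. A continuous tame tensor field is bounded with respect to any tame Riemannian metric.

- An identity involving $\Psi_n$ holds \emph{on the ends}, if there is $n_1$ such that it holds on $\{n_1<x<n-n_1\}$ for all odd $n>2n_1$.

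We have $\iota(z,t)=(\bar z,-t)$, and $\Psi_n(z,t)=(\lambda^{-1}\bar z+\mathrm{const},\lambda t)$ on the ends. So both maps are smooth in the orbifold charts, and both reverse the orientation of the leaves.

\begin{lemma}\label{isop}
Let $m$ be large. Then the universal orbifold cover $\tilde N$ is a manifold. For each tame Riemannian metric on $N$ there is a constant $C_0$ such that every piecewise smooth loop in $\tilde N$ bounds a disc whose area is at most $C_0$ times the length of the loop.
\end{lemma}

\begin{proof}
We use the construction in the $2\pi$ theorem of Gromov and Thurston \cite{BlH}. It replaces a hyperbolic cusp by a solid torus with any prescribed meridian of length greater than $2\pi$ on the bounding horotorus. The new metric has negative curvature, agrees with the old one near the boundary, and is invariant under the torus action. Suppose now that $m$ times a given slope is longer than $2\pi$. We apply the construction to an $m$-fold cover of the cusp and divide by $\Z_m$. This gives a filling along the given slope whose core has local group $\Z_m$.

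The map $\Theta$ identifies the exterior of $L$ with that of $L^+$. The latter is the infinite cyclic cover of the truncated hyperbolic manifold from Lemma \ref{rods}. The orbifold $N$ is obtained from it by filling along the meridians of $L^+$, except at $\Gamma_0$ and $\iota\Gamma_0$, where two other slopes are used. For large $m$ we can fill the eight meridians in $T^3$ as above, lift the resulting metric, and then change the fillings at $\Gamma_0$ and $\iota\Gamma_0$. We get a tame metric on $N$ with sectional curvature at most $-a_0^2<0$.

The universal cover of a complete orbifold of nonpositive curvature is a Hadamard manifold \cite[Chapter III.$\mathcal G$]{BH}. By comparison, the geodesic cone over a loop in $\tilde N$ has area at most $1/a_0$ times the length of the loop. Since any two tame metrics are bi-Lipschitz equivalent, the lemma follows.
\end{proof}

From now on we fix such a prime $m$.

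\begin{lemma}\label{leaf}
There is a smooth tame metric $g$ along the leaves of $N$ whose curvature $-\kappa$ lies between two negative constants, such that $\iota^*g=g$, and $\Psi_n^*g=g$ on the ends.
\end{lemma}

\begin{proof}
Because of the circles in $L$, there is $R_0$ such that each point $(z,t)$ satisfies $\lambda|z-z_i(t)|\le R_0$ for some $i$. Let $\chi$ be a smooth non-increasing function on $[0,\infty)$ with compact support, such that $\chi(0)=1$ and $\chi'<0$ on $[0,R_0^{2/m}]$. Define $\psi$ on $(0,\infty)$ by
$$r\psi'(r)=-(1-\tfrac1m)\chi(r^{2/m}),\qquad \psi(r)=0\text{ for large }r.$$
The Laplacian of $\psi(|z|)$ is nonnegative for $z\ne0$ and positive for $0<|z|\le R_0$. Moreover $\psi(r)+(1-\frac1m)\log r$ is a smooth function of $r^{2/m}$ with positive derivative at 0. Hence
$$g^+=e^{2\sum_i\psi(|z-z_i(t)|)}|dz|^2,\qquad g^-=\lambda^2e^{2\sum_i\psi(\lambda|z-z_i(t)|)}|dz|^2$$
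are smooth leafwise metrics of negative curvature, also in the charts $(\zeta,t)$. They are tame and $\iota$-invariant, and $\Psi_n^*g^-=g^+$ on the ends.

By tameness their curvatures $K^\pm$ are bounded away from zero. Write $g^-=e^{2u}g^+$, where $u$ is smooth and tame. Set $g=e^{2\vartheta_0u}g^+$ with $\vartheta_0=\vartheta(x/n_0)$. The curvature of $g$ is
$$e^{-2\vartheta_0u}\big((1-\vartheta_0)K^++\vartheta_0e^{2u}K^-+O(1/n_0)\big).$$
So $g$ has the required properties, if $n_0$ is a large constant.
\end{proof}

We also fix a smooth tame vector field $T^N$ on $N$ such that
$$dt(T^N)=1,\qquad \iota_*T^N=-T^N,\qquad (\Psi_n)_*T^N=\lambda T^N\ \text{ on the ends}.$$
To obtain it, choose a periodic field with $dt(T^N)=1$ on the right end, and transport it to the left end by the last formula. Then extend it by a partition of unity, and replace it by $\frac12(T^N-\iota_*T^N)$.

\subsection{The coframes on $X$}

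Let $X$ be the space of $g$-unit vectors tangent to the leaves of $N$. The local groups $\Z_m$ act freely on these vectors, so $X$ is a smooth 4-manifold. Let $\xi$ be the generator of the leafwise geodesic flow $\Phi_\sigma$, let $V$ generate the rotation of unit vectors, and let $H=[V,\xi]$. We have the standard relations
\begin{equation}\label{brackets}
[V,\xi]=H,\qquad [V,H]=-\xi,\qquad [\xi,H]=-\kappa V.
\end{equation}
The flow of $T^N$ maps leaves to leaves, so it acts on their oriented tangent lines. This defines a lift $T_0$ of $T^N$ to $X$. We lift the symmetries to $X$ by
$$\hat\Psi_n=d\Psi_n,\qquad \hat\iota=-d\iota .$$
These lifts commute. For $T=T_0$ they satisfy
\begin{equation}\label{symX}
\begin{aligned}
(\hat\Psi_n)_*(T,\xi,H,V)&=(\lambda T,\xi,-H,-V)\quad\text{on the ends},\\
\hat\iota_*(T,\xi,H,V)&=(-T,-\xi,H,-V).
\end{aligned}
\end{equation}
Since $dt$ is closed, we can write $[\xi,T_0]=k\xi+p_1H+p_2V$ with smooth tame functions $k,p_1,p_2$.

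\begin{lemma}\label{lemT}
There are smooth tame vector fields $T_l\equiv T_0\bmod(H,V)$, $l\ge1$, which satisfy (\ref{symX}) and
$$[\xi,T_l]=k\xi+\nu_lV,\qquad \sup|\nu_l|\to0.$$
They converge uniformly to a bounded continuous field $T_\infty$, which is of class $C^1$ along the orbits of $\xi$ and satisfies $L_\xi T_\infty=k\xi$.
\end{lemma}

\begin{proof}
For a function $u$ let $T=T_0+uH+(p_1+\xi u)V$. By (\ref{brackets})
$$[\xi,T]=k\xi+(\xi^2u-\kappa u+p_3)V,\qquad p_3=p_2+\xi p_1 .$$
Choose $a_1>0$ with $a_1^2\ge\sup\kappa$. On bounded continuous functions consider the operator
$$\Gg f=\frac1{2a_1}\int_\R e^{-a_1|\sigma|}f\circ\Phi_\sigma\,d\sigma .$$
It satisfies $(a_1^2-\xi^2)\Gg f=f$ and $\|\Gg\|\le a_1^{-2}$. Since $\inf\kappa>0$, the operator $(a_1^2-\kappa)\Gg$ has norm less than 1. Hence
$$u_\infty=\Gg\sum_{i=0}^\infty\big((a_1^2-\kappa)\Gg\big)^ip_3$$
solves the equation $\xi^2u-\kappa u+p_3=0$.

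Let $\chi:\R\to[0,1]$ be a smooth even function with compact support which equals 1 near 0. Define $\Gg_l$ by inserting the factor $\chi(\sigma/l)$ in the integral for $\Gg$, and set
$$u_l=\Gg_l\sum_{i=0}^l\big((a_1^2-\kappa)\Gg_l\big)^ip_3 .$$
The kernel of $\Gg-\Gg_l$ is smooth, and it tends to zero in $L^1$ together with its first two derivatives. Hence $\xi^iu_l\to\xi^iu_\infty$ uniformly for $i=0,1,2$. Let $T_l$ and $T_\infty$ be the fields given by $u_l$ and $u_\infty$.

The function $u_l$ is smooth, and its value at a point depends only on the data along an orbit segment of bounded length. So $T_l$ is tame. The construction is linear in $T_0$, and $\Gg_l$ does not change when $\xi$ is replaced by $-\xi$. Therefore $T_l$ inherits (\ref{symX}) from $T_0$.
\end{proof}

By (\ref{brackets}) and Lemma \ref{lemT}, the coframe $(dt,\alpha,h,\theta)$ dual to $(T_l,\xi,H,V)$ satisfies (\ref{strX}) with $\nu=\nu_l$. The form $\alpha$ does not depend on $l$, and $d\alpha(T_l,\xi)=k$.

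\subsection{The 1-form $c$}

The next proposition provides an exact 2-form which is positive on the planes spanned by $T_\infty$ and $\xi$. In the language of Sullivan \cite{Sullivan}, this plane field has no structure cycles. It is important for us that $c$ does not depend on $l$.

\begin{proposition}\label{propc}
There is a smooth tame $\hat\iota$-invariant 1-form $c$ on $X$ such that $dc(T_l,\xi)\ge1$ for all large $l$.
\end{proposition}

\begin{proof}
The flow of $T^N$ identifies $\tilde N$ with $P\times\R$, where $P$ is a simply connected surface and $T^N=\p_t$. The metric $g$ becomes a family of complete metrics $g_t$ on $P$ with pinched negative curvature, and $\p_tg_t$ is uniformly bounded with respect to $g_t$. Let $d_t$ be the distance function of $g_t$. Let $C_0$ be the constant of Lemma \ref{isop} for the tame metric $g_t+dt^2$, and set $s_0=2C_0$.

For a $g_t$-unit vector $v$ let $q(\sigma)$ be the $g_t$-geodesic with $q'(0)=v$. For $R\ge1$ and $|s|\le s_0$ we set
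$$D_s(v,t)=d_{t+s}(q(0),q(R)).$$
The deck transformations act on $P\times\R$ by diffeomorphisms of $P$ and translations of $\R$. So $D_s$ is a function on $X$. It is smooth in $(v,t,s)$, since $q(0)\ne q(R)$ and the $(P,g_t)$ are Hadamard surfaces. It is tame, since the path $q|_{[0,R]}$ can be straightened to a $g_{t+s}$-geodesic inside a ball of bounded radius. Below, the constant $C_1$ and the constants in $O(\cdot)$ do not depend on $v,t,s,\sigma$ or $R$.

\emph{Step 1. The flaring inequality.} Consider the loop in $\tilde N$ formed by the vertical segments over $q(0)$ and $q(R)$ between the levels $t\pm s_0$, and by the leafwise geodesics which join their endpoints. Its length is $D_{s_0}+D_{-s_0}+4s_0$. The function
$$\psi(p,t')=(d_{t'}(q(0),p)^2+\eps^2)^{1/2}$$
is smooth on $\tilde N$, and $|d\psi\we dt|\le1$. We apply Stokes' theorem to $\psi\,dt$ on the disc given by Lemma \ref{isop}, and we let $\eps\to0$. This yields
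$$\int_{-s_0}^{s_0}D_s\,ds\le C_0(D_{s_0}+D_{-s_0}+4s_0).$$
The metrics $g_t$ and $g_{t+s}$ are uniformly bi-Lipschitz equivalent, so $D_s/R$ is bounded away from zero. Since $s_0=2C_0$, we obtain
\begin{equation}\label{flare}
\begin{aligned}
\int_{-s_0}^{s_0}s\,\p_sD_s\,ds&=s_0(D_{s_0}+D_{-s_0})-\int_{-s_0}^{s_0}D_s\,ds\\
&\ge\int_{-s_0}^{s_0}D_s\,ds-4s_0^2\ \ge\ \frac R{C_1}-4s_0^2 .
\end{aligned}
\end{equation}

\emph{Step 2. The derivative of $D_s$ along $T_\infty$.} We claim that
\begin{equation}\label{mean}
\frac1{R^2}\int_0^{R^2}\big(T_\infty D_s+kD_s-\p_sD_s\big)\circ\Phi_\sigma\,d\sigma=O(1).
\end{equation}
Fix $v,t,s$, and write $k(\sigma)$ for the value of $k$ at $\Phi_\sigma(v,t)$. The curve $q$ is a uniform quasi-geodesic for $g_{t+s}$. Let $\mathcal B$ be a Busemann function of $g_{t+s}$ at the ideal point $q(-\infty)$, increasing away from this point, and let $b_s(\sigma)=\frac d{d\sigma}\mathcal B(q(\sigma))$. Both $k$ and $b_s$ are $O(1)$.

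By the Morse lemma, the $g_{t+s}$-ray from $q(\sigma+R)$ to $q(-\infty)$ passes within distance $O(1)$ of $q(\sigma)$. Hence at the point $\Phi_\sigma(v,t)$ we have
\begin{equation}\label{bus}
D_s=\int_\sigma^{\sigma+R}b_s+O(1).
\end{equation}
By comparison with the Euclidean plane, the angle at $q(\sigma+R)$ between this ray and the segment to $q(\sigma)$ is $O(1/R)$. So the derivative of $d_{t+s}(q(\sigma),\cdot)$ in the direction $q'(\sigma+R)$ equals $b_s(\sigma+R)+O(1/R)$.

The equation $L_\xi T_\infty=k\xi$ shows that $d\Phi_R$ maps the vector $T_\infty$ at $\Phi_\sigma(v,t)$ to $T_\infty-(\int_\sigma^{\sigma+R}k)\,\xi$. The projection of $T_\infty$ to $P$ is bounded, and $dt(T_\infty)=1$. The chain rule now gives, at the point $\Phi_\sigma(v,t)$,
$$T_\infty D_s=\p_sD_s-b_s(\sigma+R)\int_\sigma^{\sigma+R}k+O(1).$$
Together with (\ref{bus}) this shows that the integrand in (\ref{mean}) equals, up to $O(1)$,
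$$k(\sigma)\int_\sigma^{\sigma+R}b_s-b_s(\sigma+R)\int_\sigma^{\sigma+R}k
=-\frac d{d\sigma}\int_\sigma^{\sigma+R}\!\!\int_{\sigma'}^{\sigma+R}k(\sigma')b_s(\sigma'')\,d\sigma''d\sigma' .$$
The double integral is $O(R^2)$. This proves (\ref{mean}).

\emph{Step 3. Averaging along the flow.} Let $c_0=\big(\int_{-s_0}^{s_0}sD_s\,ds\big)\alpha$. Since $\alpha(T_\infty)=0$ and $d\alpha(T_\infty,\xi)=k$, we have
$$dc_0(T_\infty,\xi)=\int_{-s_0}^{s_0}s\,(T_\infty D_s+kD_s)\,ds .$$
By (\ref{flare}) and (\ref{mean}) we can fix $R$ so that this function has mean value at least 3 on every orbit segment of length $R^2$. Next we fix $l_0$ such that $|dc_0(T_l-T_\infty,\xi)|\le\frac12$ for all $l\ge l_0$. Set
$$f=dc_0(T_{l_0},\xi),\qquad u=\frac1{R^2}\int_0^{R^2}(R^2-\sigma)f\circ\Phi_\sigma\,d\sigma,\qquad c_1=c_0-u\,dt .$$
The form $c_1$ is smooth and tame. Integration by parts gives
$$f+\xi u=\frac1{R^2}\int_0^{R^2}f\circ\Phi_\sigma\,d\sigma\ge\frac52 .$$
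Hence for $l\ge l_0$ we get $dc_1(T_l,\xi)=dc_0(T_l,\xi)+\xi u\ge f-1+\xi u\ge1$. The involution $\hat\iota$ reverses both $T_l$ and $\xi$, so $c=\frac12(c_1+\hat\iota^*c_1)$ satisfies the same inequality.
\end{proof}

\section{Compact manifolds with $b_3=0$ admitting closed $G_2$-structures}

In this section we combine the two factors. In subsection 5.1 we glue the ends of $X\times F$ and obtain compact manifolds $M_n$ with exact definite 3-forms. In subsection 5.2 we compute their cohomology and state our result.

\subsection{The manifolds $M_n$}

Let $n$ be large and odd. Then $\hat\Psi_n$ is a diffeomorphism from $U_n=\{\frac n4<x<\frac{3n}4\}\subset X$ onto $\{-\frac{3n}4<x<-\frac n4\}$. Take two copies of $\{|x|<\frac{3n}4\}\subset X$, and glue the right end of each copy to the left end of the other one by $\hat\Psi_n$. We obtain a compact 4-manifold $X_n$. It is the leafwise unit tangent bundle of an orbifold $N_n$ with underlying space $Y_n=W/\langle\Psi_n^2\rangle$.

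Let $\hat\Psi$ be the involution of $X_n$ which exchanges the two copies. It covers the action of $\Psi_n$ on $Y_n$. The group $G=\Z_2\times\Z_2$ acts on $X_n\times F$ with generators
$$\tau_1=(\hat\Psi,\iota),\qquad \tau_2=(\hat\iota,j).$$
The elements $\tau_1$ and $\tau_1\tau_2$ shift the coordinate $x\in\R/2n\Z$ of $X_n$ by $n$, and $j$ has no fixed point on $F$. So the action is free, and
$$M_n=(X_n\times F)/G$$
is a compact 7-manifold.

\begin{proposition}\label{form}
For every sufficiently large odd $n$ the manifold $M_n$ admits a smooth exact definite 3-form.
\end{proposition}

\begin{proof}
We use the forms of Propositions \ref{propF} and \ref{propc}, and the coframe on $X$ dual to $(T_l,\xi,H,V)$. For a number $w\in[0,1]$ we set
$$\rho_w=1-w+w\lambda,\qquad c_w=(1-w)c+w\hat\Psi_n^*c\quad\text{on }U_n.$$
If $l$ is large and $n$ is large compared with $l$, then (\ref{symX}) holds on $U_n$. In this case $dc_w(T_l,\xi)\ge1$, and the coefficients of $c_w$ and $dc_w$ are at most $\lambda$ times the supremum of those of $c$ and $dc$. The fields $T_l$ are uniformly bounded. Hence condition (i) of Lemma \ref{crit} holds for $(1,c)$ on $X\times F$ and for $(\rho_w,c_w)$ on $U_n\times F$, with a constant $C$ independent of $l$, $n$ and $w$.

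We choose the constants in the following order. First let $\delta=\delta(C)$. Then fix a large $l$ with $\sup|\nu_l|\le\delta^2$. Since the coframe on $X$ is tame, condition (iii) holds for some $C'$. Finally let $\Lambda=\Lambda(C,C')$. None of these constants depends on $n$.

Let $\beta=\beta(1,c)$ be the form (\ref{beta}) on $X\times F$. By (\ref{symF}) and (\ref{symX}) it is invariant under $(\hat\iota,j)$, and on $U_n\times F$ we have
$$\beta':=(\hat\Psi_n,\iota)^*\beta=\beta(\lambda,\hat\Psi_n^*c).$$
The manifold $(X_n\times F)/\langle\tau_1\rangle$ is obtained from $\{|x|<\frac{3n}4\}\times F$ by identifying the two ends by means of $(\hat\Psi_n,\iota)$. Let $\chi:[\frac14,\frac34]\to[0,1]$ be a smooth function which equals 0 near $\frac14$ and 1 near $\frac34$. We define
$$\beta_n=\beta\ \text{ for }|x|\le\tfrac n4,\qquad \beta_n=(1-\chi(x/n))\beta+\chi(x/n)\beta'\ \text{ on }U_n\times F.$$
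This is a $\tau_2$-invariant 2-form of class $C^1$ on $(X_n\times F)/\langle\tau_1\rangle$, so it descends to $M_n$.

For $|x|\le\frac n4$ the form $d\beta_n$ is definite by Lemma \ref{crit}. At a point of $U_n\times F$ where $\chi(x/n)=w$ we have
$$d\beta_n=d\beta(\rho_w,c_w)+\frac1n\chi'(x/n)\,dx\we(\beta'-\beta).$$
By Lemma \ref{crit} the first term lies in a compact set of definite forms which is independent of $n$. The second term has coefficients $O(1/n)$, because $dx$ and $\beta$ are tame. Hence $d\beta_n$ is definite everywhere, if $n$ is large. Since $M_n$ is compact, the differential of any smooth 2-form which is $C^1$-close to $\beta_n$ is definite as well.
\end{proof}

\subsection{Existence theorem}

\begin{lemma}\label{betti}
The manifold $M_n$ has the rational cohomology ring of $T^2\times S^5$.
\end{lemma}

\begin{proof}
We denote a character of $G$ by its signs on $\tau_1$ and $\tau_2$. The space $Y_n$ is the mapping torus of $B^2$. So $H^*(Y_n)$ has the basis
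$$1,\quad [dx],\quad [da\we db],\quad [dx\we da\we db].$$
The generators $\tau_1$ and $\tau_2$ act on $Y_n$ as $\Psi_n$ and $\iota$. Thus the first two classes have character $(++)$, and the last two have character $(-+)$.

The leaves of $N_n$ are oriented by $dx\we dy$. The rotation of unit vectors is a circle action on $X_n$ with finite stabilizers and quotient $Y_n$, so there is a Gysin sequence with real coefficients. Both $\hat\Psi$ and $\hat\iota$ reverse the orientation of the orbits. In particular the Euler class changes its sign under $\iota$. But $\iota$ acts trivially on $H^2(Y_n)$, so the Euler class vanishes. Hence as a $G$-module
$$H^i(X_n)\cong H^i(Y_n)\oplus\big(H^{i-1}(Y_n)\otimes(--)\big).$$
The $G$-module $H^*(F)$ is given by Lemma \ref{homF} and Poincar\'e duality. We collect the characters in a table.
$$
\begin{array}{c|ccccc}
i & 0 & 1 & 2 & 3 & 4\\ \hline
H^i(X_n) & (++) & (++),(--) & (-+),(--) & (-+),(+-) & (+-)\\
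H^i(F) & (++) & (++) & (+-) & (+-) &
\end{array}
$$
The cohomology of $M_n$ is the $G$-invariant part of $H^*(X_n)\otimes H^*(F)$. The character $(++)$ contributes classes of degrees $0,1,1,2$, and the character $(+-)$ contributes classes of degrees $5,6,6,7$. The other two characters do not occur in $H^*(F)$. The product of the two classes of degree 1 is nonzero. Poincar\'e duality now determines the rational cohomology ring.
\end{proof}

We summarize our construction in the following

\begin{theorem}\label{main}
There are infinitely many compact 7-manifolds, pairwise not homotopy equivalent, which admit a closed $G_2$-structure and have the rational cohomology ring of $T^2\times S^5$. In particular their third Betti number is zero.
\end{theorem}

\begin{proof}
By Proposition \ref{form} and Lemma \ref{betti} it suffices to show that the $M_n$ have infinitely many different fundamental groups. The singular link $L_n$ of $N_n$ has at least $4n$ components, so $b_1(Y_n\setminus L_n)\ge4n$. The group $\pi_1(X_n\times F)$ maps onto the orbifold fundamental group of $N_n$, and hence onto $H_1(Y_n\setminus L_n;\Z_m)$. So it needs at least $4n$ generators. It has index 4 in $\pi_1(M_n)$, and therefore $\pi_1(M_n)$ needs at least $n$ generators.
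\end{proof}

\begin{remark}
a) Every closed $G_2$-structure on $M_n$ is exact, and none is torsion-free \cite{Bonan}. In particular the non-existence theorem of \cite{FMR} does not extend from compact quotients of Lie groups to all compact manifolds.\\
b) A closed definite 3-form restricts to the volume form on each associative submanifold. By Stokes' theorem, no closed $G_2$-structure on $M_n$ has a compact associative submanifold.\\
c) A compact symplectic manifold of positive dimension has $b_2>0$. Theorem \ref{main} shows that this obstruction has no analogue for closed definite 3-forms.
\end{remark}

\end{document}
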